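\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\numero}[1]{\refstepcounter{section}\begin{center}{\bf \thesection.\ #1}\end{center}}
\newcommand{\subnumero}[1]{\begin{center}{\em #1}\end{center}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\Oo}{{\cal O}}
\newcommand{\Xx}{{\cal X}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Ii}{{\cal I}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\pp}{{\bf P}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\Ga}{{\bf G}_a}
\newcommand{\Fl}{{\bf F}_\ell}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\up}{{\textstyle\prod^{*}}}

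\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Which $n$-stacks have geometric mapping stacks?}

In the paper which introduces geometric $n$-stacks, Simpson \cite{Si} proves that $Hom(X/S,T)$ is locally geometric when $X\to S$ is flat and projective and $T$ is connected, with $\pi_1$ affine and the higher $\pi_i$ vector spaces. The ground field is algebraically closed of characteristic zero, and the proof climbs the Postnikov tower of $T$. When $T$ is not connected its homotopy groups can jump, and its truncations need not be geometric. Five conjectures in \cite{Si} concern more general coefficients. The aim here is to find exactly which $T$ can be used, over an arbitrary base.

Call $T$ {\em admissible} if, at every geometric point, all the groups $\pi_i$ with $i\geq1$ are affine and those with $i\geq2$ contain no copy of $\Gm$. The main result (Theorems \ref{main} and \ref{iff}) is the following.
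\begin{quote}\small
A locally geometric $n$-stack $T$ over a scheme is admissible if and only if $Hom(X/S,T)$ is locally geometric for every proper, flat, finitely presented $X\to S$ over that scheme. The mapping stacks are then admissible. If $T$ is not admissible, algebraicity already fails for one fixed family of projective surfaces.
\end{quote}
Nothing is assumed about $\pi_0$, about flatness of the $\pi_i$, or about the characteristic. The higher $\pi_i$ may be disconnected, or non-reduced and of multiplicative type like $\mu_p$. We also show that in characteristic zero $Hom(X_{DR},T)$ is geometric, so of finite type, for $X$ smooth projective and $T$ admissible and geometric (Theorem \ref{derham}). Thus Conjectures 1 and 5 of \cite{Si} are true, the first in its flat form, while Conjectures 2, 3 and 4 are false.

For $n=1$ the best result I know is that of Hall and Rydh \cite{HR}, who prove by Tannaka duality that affine stabilizers suffice. They also give a counterexample when the stabilizer is an abelian variety, and they allow $X$ to be a stack, which I don't. Related Tannakian results are in \cite{BHL} and \cite{HLP}. For $n\geq2$, Simpson \cite{Si2} goes on to treat certain flat families of coefficients, and Lurie's representability theorem \cite{Lu} reduces algebraicity to the algebraization of formal maps. For $T=K(G,n)$ with $G$ finite flat the question is the representability of flat cohomology. Bragg and Olsson \cite{BO} prove this in characteristic $p$, generically for projective morphisms and globally for certain pairs $(X,G)$. Madapusi and Mondal \cite{MM} treat smooth proper morphisms of $p$-adic formal spaces. Corollary \ref{flat} covers all proper flat morphisms of finite presentation. That $\Gm$ behaves badly in degrees $\geq2$ is well known, see \cite{BO}. The admissible stacks include To\"en's ``champs sp\'eciaux'' \cite{To2}, whose higher $\pi_i$ are unipotent.

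Quasi-coherent sheaves don't see $K(\zz/2,2)$ in characteristic zero, so Tannaka duality can't give the theorem. Instead I view a formal completion of $X$ as a flat simplicial scheme over $X$, and ask whether a map to $T$ descends along it. This question is local on $X$, and it can be reduced to the residue fields, where Postnikov towers are available again. The idea of passing between strata by formal glueing comes from \cite{HR}.

The paper goes as follows. Section 1 collects definitions and known facts. Section 2 introduces the simplicial schemes just mentioned, and \S3 proves algebraization. In \S4 we show that admissibility is necessary. Algebraicity is proved in \S5 and quasi-compactness of the diagonals in \S6. De Rham cohomology is treated in \S7.

\bigskip

Stacks are fppf sheaves of spaces, and all limits are homotopy limits. Truncations, homotopy sheaves and cohomology of group schemes are taken in the fppf topology. If $T$ and $Y$ lie over the same base, $T(Y)$ is the space of maps over that base. For a simplicial scheme we put $T(Y_\bullet)=\Tot T(Y_q)$.

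\numero{Definitions}

An {\em Artin $n$-stack} is always locally of finite presentation over its base (``slightly geometric'' in \cite{Si}). It is {\em geometric} if it and all its iterated diagonals are quasi-compact. It is {\em locally geometric} if its iterated diagonals are quasi-compact, that is, if it is a union of geometric open substacks. For $T\to X\to S$, the stack of sections is
$$\Gamma(X/S,T):\ S'\mapsto T(X\times_SS').$$
The stack $Hom(X/S,T)$ is the case where $T$ is pulled back from $S$.

The paths between two points $s_1,s_2\in T(Y)$ are the sections of a stack $\Isom(s_1,s_2)\to Y$. Say that a geometric stack has {\em level} $-1$ if it is affine over its base, and level $\leq m$ if its $\Isom$ stacks have level $\leq m-1$. Every geometric $n$-stack has finite level. An {\em atlas} of a geometric stack is a smooth surjection from an affine scheme. I use the following known facts.

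\smallskip\noindent
{\bf (1)} Artin stacks may be defined using either smooth or flat atlases, and being geometric is fppf local on the base \cite{To1}.

\smallskip\noindent
{\bf (2)} Geometric stacks and their morphisms spread out over filtered colimits of rings (\cite{KP}, Theorem 2.1.13). An Artin $n$-stack $T$ commutes with filtered colimits of rings. Since its values are $n$-truncated, so does $\Tot T(-)$.

\smallskip\noindent
{\bf (3)} Let $Y\subset Y'$ be a square-zero extension with ideal $N$, and $s\in T(Y)$. The extensions of $s$ to $Y'$ are the null-homotopies of a functorial obstruction in $Map(s^*L_T,N[1])$, where $L_T$ is the cotangent complex \cite{TV}.

\smallskip\noindent
{\bf (4)} A geometric stack over a noetherian ring has a finite partition into locally closed {\em strata} $Z$ with the following properties: $\pi_0(Z)$ is an affine scheme, the $\pi_i(Z)$ are flat group spaces of finite type, and the $\tau_{\leq i}Z$ are geometric (\cite{To2}, \S\S2.2--2.3). In particular, if $t$ is a rational point of $T$ over a field, the $\pi_i(T,t)$ are algebraic groups, and the image of $t$ is a connected locally closed substack $T_t$.

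\smallskip
Call an algebraic group {\em almost unipotent} if it is commutative and affine and geometrically contains no $\Gm$. So $T$ is admissible when $\pi_1$ is affine and the higher $\pi_i$ are almost unipotent. Two more facts describe these groups and their cohomology.

\smallskip\noindent
{\bf (5)} An almost unipotent group is an extension of a unipotent group by a finite group of multiplicative type (\cite{DG}, IV.2.2.5 and IV.3.1.1). After a finite Galois extension it is therefore an iterated extension of groups of four kinds: $\Ga$; the kernel of an epimorphism $\Ga\to\Ga$; $\zz/\ell$ for a prime $\ell$ invertible in the field; and $\mu_p$ in characteristic $p$.

\smallskip\noindent
{\bf (6)} If an ${\bf F}_p$-algebra $A$ has a finite $p$-basis, then $R\Gamma(A,\mu_p)[1]$ is functorially the complex $1-C:Z^1_A\to\Omega^1_A$. Here $Z^1_A$ is the module of closed forms and $C$ is the Cartier operator. This is classical for smooth $A$, and in general is a case of the derived Hoobler sequence of \cite{BO}.

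\begin{lemma}\label{constr}
Admissibility is preserved by fiber products, and so passes to $\Isom$ stacks. If $T$ is geometric over a noetherian ring, the set of points where it is admissible is constructible.
\end{lemma}
\pf Affine groups are closed under subquotients and extensions, and so are almost unipotent groups among commutative ones. The first statement follows from the long exact homotopy sequence.

By (4), the second is a question about a group space $G$ of finite type over an integral scheme. We may make a generically finite base change. Each of the following spreads out from the generic point: $G$ is affine; an open subgroup of $G$ surjects onto a nonzero abelian variety; $G$ has a finite homomorphism to a group of unitriangular matrices; $G$ contains $\Gm$. By Chevalley's theorem one of the first two holds generically. For commutative affine $G$, so does one of the last two.
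\eop

In particular the very presentable geometric stacks of \cite{Si} are admissible, since they are so at closed points.

\begin{lemma}\label{union}
A quasi-coherent sheaf $F$ on a geometric stack over a noetherian base is the filtered union of its coherent subsheaves.
\end{lemma}
\pf This is the usual argument. For an atlas $v$, write $v^*F$ as a filtered union of coherent $M_i$. Then $F\subset v_*v^*F=\bigcup v_*M_i$. The subsheaf $F\cap v_*M_i$ is coherent because its pullback embeds in $M_i$.
\eop

\numero{Resolutions}

Call a ring $A$ {\em good} if it is quasi-excellent and $A/pA$ is $F$-finite for every prime $p$. Good rings are stable under extensions of finite type and localization. They are also stable under completion along an ideal, by a theorem of Gabber \cite{KS}. The map $A\to\widehat A$ is regular. It is relatively perfect modulo each $p$, since Frobenius is finite and so commutes with completion.

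Let $X$ be a separated algebraic space of finite type over a good ring. A {\em resolution} of $X$ is a simplicial object $\pi:Y_\bullet\to X$, consisting of spectra of good rings, such that:

\smallskip\noindent
R1---each $Y_q\to X$ is regular, and relatively perfect modulo every prime;

\noindent
R2---for each quasi-coherent $M$, the map $M\to\pi_{\bullet*}\pi_\bullet^*M$ is a quasi-isomorphism;

\noindent
R3---for each prime $\ell$ and each \'etale sheaf $F$ of $\Fl$-modules, the map $R\Gamma(X,F)\to R\Gamma(Y_\bullet,F)$ is an isomorphism.

\smallskip\noindent
When $X=\Spec A$ we also speak of the cosimplicial ring $B^\bullet=\Oo(Y_\bullet)$ as a resolution of $A$. The next lemma is what lets us work in mixed characteristic.

\begin{lemma}\label{supports}
Assume R1 and R2. Then $R\Gamma_{V(\ell)}(X,F)\to R\Gamma_{V(\ell)}(Y_\bullet,F)$ is an isomorphism for every sheaf $F$ of $\Fl$-modules. Hence R3 for $\ell$ is equivalent to the same condition over $X[1/\ell]$.
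\end{lemma}
\pf By \'etale descent assume $X=\Spec A$. Let $D(F)$ be the cone of the map. It lies in degrees $\geq-1$, and $D$ is exact and commutes with filtered colimits. A constructible $F$ embeds in a finite sum of direct images of $\Fl$ from absolute integral closures $A^+$ of quotient domains of $A$ (SGA 4, IX 2.14). It suffices to show that $D$ vanishes on these. Indeed, if $H^jD=0$ identically for $j<i$, then $H^iD$ is left exact, so it then vanishes on constructible sheaves and hence on all sheaves.

Thus we must compare $A^+$ with $A^+\otimes_AB^\bullet$, with constant coefficients. If $\ell=0$ in $A^+$, use the Artin--Schreier sequence and R2. Otherwise let $E$ be $A^+$ or one of the rings $A^+\otimes_AB^q$. It has no $\ell$-torsion. Frobenius $E/\ell^{1/\ell}\to E/\ell$ is bijective for $A^+$, and then in general by R1. So the $\ell$-adic completion of $E$ is perfectoid. Its tilt $E^\flat$ has a nonzerodivisor $t$, coming from $(A^+)^\flat$, with $E^\flat/t=E/\ell$.

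By \cite{CS}, Theorem 2.2.7, the $\ell$-henselization of $E$ has functorially the same $\Fl$-cohomology as $E^\flat$, and this remains true after inverting $\ell$ and $t$ respectively. Therefore
$$R\Gamma_{V(\ell)}(E,\Fl)=R\Gamma_{V(t)}(E^\flat,\Fl)={\rm fib}\big(\varphi-1\ \mbox{ on }\ E^\flat[1/t]/E^\flat\big)[-1].$$
The module $E^\flat[1/t]/E^\flat$ has an exhaustive increasing filtration with quotients $E/\ell$. We conclude by R2.
\eop

\begin{lemma}\label{res}
{\rm(a)} Resolutions are preserved by base change along $\Spec A'\to X$ essentially of finite type.

{\rm(b)} If $B^\bullet$ is a resolution of $A$ and $f\in A$, then the $f$-adic completion $\widehat B^\bullet$ is a resolution of $\widehat A$.

{\rm(c)} Let $X$ be proper over a good $I$-adically complete ring $R$. Let $U_\bullet$ be the nerve of an affine \'etale cover of $X$, and $Y_q$ the spectrum of the $I$-adic completion of $\Oo(U_q)$. Then $Y_\bullet$ is a resolution of $X$.
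\end{lemma}
\pf (a) Only R3 needs proof, and by Lemma \ref{supports} we may invert $\ell$. Let $g:\Spec A'\to X$ be the map. By Popescu's theorem and smooth base change, $Rg_*$ commutes with pullback along the regular maps $Y_q\to X$. Apply R3 to $Rg_*F$.

(b) The map $\widehat A\to\widehat B^q$ is flat, and it is regular modulo $f$. So it is formally smooth at the maximal ideals of $\widehat B^q$, and hence regular by Andr\'e's theorem \cite{An}. It is relatively perfect modulo $p$ because $A\to\widehat A$ and $A\to\widehat B^q$ are. For a finite $\widehat A$-module $M$, R2 follows by taking the limit of R2 for the modules $M/f^kM$. The general case follows by filtered colimits. For R3, use Gabber's theorem \cite{Ga} that a henselian pair has the same torsion cohomology as its closed subscheme. This reduces us to $A/f$ and $B^\bullet/f$, which are covered by (a).

(c) R1 is clear. By Gabber's theorem and proper base change, both sides of R3 are the cohomology of $X\otimes R/I$. For R2 we may assume $M$ coherent. Let $N$ be the cone of the map in R2, and let $F$ be coherent. The complex $RHom_{Y_q}(F,M)$ is the derived $I$-adic completion of $RHom_{U_q}(F,M)$. So its totalization is the completion of $RHom_X(F,M)$, which is already complete since its cohomology modules are finite over $R$. Thus $RHom_X(F,N)=0$. If $N$ were nonzero, we could take for $F$ a nonzero coherent subsheaf of its lowest cohomology sheaf, and get a contradiction.
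\eop

\subnumero{Descent over a field}

Say that $s\in T(Y_\bullet)$ {\em descends} if it comes from $T(X)$. Say that it {\em descends linearly} if, for every quasi-coherent sheaf $F$ on $T$, the sheaf $s^*F$ on $Y_\bullet$ is pulled back from $X$. By R2 this means that $\pi^*\pi_*s^*F\to s^*F$ is an isomorphism, where $\pi_*$ is the underived direct image from $Y_\bullet$. By Lemma \ref{union} it suffices to check this for coherent $F$. The condition is preserved by affine base change on $X$: apply it to the direct image of a sheaf on the base change of $T$.

\begin{lemma}\label{field}
Let $B^\bullet$ be a resolution of a field $K$, and $T$ an admissible geometric stack over $K$. Then $T(K)\to T(B^\bullet)$ is fully faithful. A point which descends linearly descends after a finite extension of $K$.
\end{lemma}
\pf First, $R\Gamma(K,G)=R\Gamma(B^\bullet,G)$ for almost unipotent $G$. By Galois descent and (5) it suffices to check this for $\Ga$, $\zz/\ell$ and $\mu_p$. The first two cases are R2 and R3. In characteristic $p$, the field $K$ has a finite $p$-basis, which by R1 is a $p$-basis of each $B=B^q$. Thus $\Omega^1_B=\Omega^1_K\otimes_KB$ and $Z^1_B=Z^1_K\otimes_{\varphi(K)}\varphi(B)$, where $\varphi$ is Frobenius. The case of $\mu_p$ follows from (6) and R2.

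Now let $t\in T(K)$ and $G=\pi_1(T,t)$. The fiber of $T_t\to BG$ over a $K$-point is $1$-connected, so it is a tower of principal fibrations under stacks $K(H,i)$ with $H$ almost unipotent. By the first paragraph,
\begin{equation}\label{cart}
T_t(K)=T_t(B^\bullet)\times_{BG(B^\bullet)}BG(K).
\end{equation}
The map $BG(K)\to BG(B^\bullet)$ is fully faithful, since $G$ is affine and $H^0(B^\bullet)=K$. So the same holds for $T_t$. If $t'\in T(K)$ is not in $T_t$, there are no paths from $t$ to $t'$ on either side. This proves the first statement.

Suppose $s$ descends linearly. For a closed substack $Z\subset T$, the quotient $s^*\Oo_Z$ of $B^\bullet$ is pulled back from a vector space. So $s^{-1}(Z)$ is either empty or everything, as a subscheme. Hence $s$ factors through one stratum. Its image in the affine scheme $\pi_0$ of that stratum is a $K$-point. After a finite extension, therefore, $s$ factors through some $T_t$.

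Consider the algebra of functions on the tautological $G$-torsor over $T_t$. It is the restriction of its direct image to $T$. So its pullback by $s$ is $N\otimes_KB^\bullet$ for some $K$-algebra $N$, which is nonzero and of finite type by faithful flatness. A closed point $N\to K'$ trivializes the torsor over $K'\otimes_KB^\bullet$. By (\ref{cart}), $s$ descends over $K'$.
\eop

\numero{Glueing and algebraization}

The following four statements have to be proved together. For $1$-stacks, compare \cite{HR}; the use of Popescu's theorem for glueing goes back to Moret-Bailly \cite{MB}.

\begin{theorem}\label{alg}
Let $A$ be a good ring.

{\rm(a)} Suppose $A$ is $I$-adically complete, $X$ is proper over $A$, and $T\to X$ is admissible and geometric. Put $X_k=X\otimes A/I^k$. Then $T(X)=\lim T(X_k)$.

\smallskip\noindent
In the remaining statements $T$ is admissible and geometric over $A$, and $f\in A$.

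{\rm(b)} If $D$ is any $A$-algebra and $J\subset D$ is an ideal on which $f$ acts invertibly, then $T(D)=T(D/J)\times_{T((D/J)_f)}T(D_f)$.

{\rm(c)} Let $\widehat A$ be the $f$-adic completion. For any $A$-algebra $A'$,
$$T(A')=T(A'_f)\times_{T(A'_f\otimes_A\widehat A)}T(A'\otimes_A\widehat A).$$

{\rm(d)} If $B^\bullet$ is a resolution of $A$, then $T(A)\to T(B^\bullet)$ is fully faithful. A point descends as soon as it descends over a finite extension of each residue field of $A$.
\end{theorem}
\pf We use induction on the level, for all $A$ at once. If $T$ is affine, (a) follows from Grothendieck's existence theorem and the rest follow from the corresponding statements about rings. In general, the induction hypothesis applied to $\Isom$ stacks shows that the maps in (a) and (b) are fully faithful. (In (b), first spread out the two points to an $A$-algebra of finite type.) Let $V\to T$ be an atlas.

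\smallskip
{\em A lifting property.} For any henselian pair $(E,J)$ of $A$-algebras, I claim that
\begin{equation}\label{hens}
V(E)\to V(E/J)\times_{T(E/J)}T(E)
\end{equation}
is surjective on $\pi_0$. A point of the target comes from a pair $(E_1,J_1)$ of finite type over $A$. It amounts to a section over $E_1/J_1$ of $W=V\times_T\Spec E_1$, which is smooth, admissible and of lower level. Extend this section formally, and then by (a) to the completion $\widehat E_1$. By Popescu's theorem it is defined over a smooth $E_1$-algebra $E_2$ mapping to $\widehat E_1$. The map $E_2\to E_1/J_1\to E/J$ lifts to $E$ because the pair is henselian. This gives the required point.

\smallskip
{\em Proof of} (b). Both sides define \'etale sheaves on $\Spec D$ and commute with filtered colimits. As the map is fully faithful, we may assume that $D$ is strictly henselian. We may also assume that $f$ is not a unit, so $J\neq D$. Then $(D,J)$ is a henselian pair. By Gabber's criterion (\cite{St}, Tag 09XI) this depends only on the non-unital ring $J$. Since $J=J_f$, the pair $(D_f,J_f)$ is henselian too.

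Given a point of the fiber product, lift its first component to $V(D/J)$. By (\ref{hens}), lift its second component compatibly to $V(D_f)$. The two lifts glue to a point of $V(D)$, since $V$ is affine.

\smallskip
{\em Proof of} (c). As functors of $A'$, both sides are truncated fppf sheaves commuting with filtered colimits. The map $A\to A_f\times\widehat A$ is a filtered colimit of smooth covers, so both sides satisfy descent for it. We may therefore assume that $A'$ is an algebra over $A_f$ or over $\widehat A$. The first case is trivial.

In the second case $A'\to D=A'\otimes_A\widehat A$ has a retraction, with kernel $J$ say. The element $f$ acts invertibly on the cone of the flat map $A\to\widehat A$, hence on $J$. By (b), $T(D)=T(A')\times_{T(A'_f)}T(D_f)$. Substituting this in the right side of (c) gives $T(A')$.

\smallskip
{\em Proof of} (d). For $s_1,s_2\in T(A)$, every point of $\Isom(s_1,s_2)(B^\bullet)$ descends over the residue fields, by Lemma \ref{field}. So (d) for this $\Isom$ stack gives full faithfulness for $T$, for all resolutions of all good rings. It follows that whether a point $s$ descends is an fppf local question on $\Spec A$. By (2), if $s$ descends over a local ring of $A$ then it descends over a neighborhood. Thus we may assume that $A$ is local, and use induction on its dimension $d$.

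If $d=0$, then $s$ descends over the residue field. By (3) and R2, the spaces of extensions across a square-zero ideal are the same for $A$ and for $B^\bullet$. So $s$ descends, by induction on the length.

If $d>0$, choose $f$ in the maximal ideal with $\dim A/f<d$. By induction $s$ descends over $A_f$, and to compatible points $t_k\in T(A/f^k)$. After an \'etale localization $t_1$ lifts to $V$. Then the $t_k$ lift compatibly, so they come from a point $\widehat t\in T(\widehat A)$. The images of $s$ and $\widehat t$ in $T(\widehat B^\bullet)$ agree in $\lim T(B^\bullet/f^k)$. They are therefore equivalent, by the full faithfulness in (a). By (c), our map $T(A)\to T(B^\bullet)$ is
$$T(A_f)\times_{T(\widehat A_f)}T(\widehat A)\longrightarrow T(B^\bullet_f)\times_{T(\widehat B^\bullet_f)}T(\widehat B^\bullet).$$
We have just seen that the two outer components of $s$ descend. The path joining them descends as well, because $\widehat B^\bullet_f$ is a resolution of $\widehat A_f$ by Lemma \ref{res}. So $s$ descends.

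\smallskip
{\em Proof of} (a). Take a point of $\lim T(X_k)$. Choose an affine \'etale cover $U\to X$ such that this point lifts to an atlas over $U\otimes A/I$, and form the resolution $Y_\bullet$ of Lemma \ref{res}(c). The maps $T(Y_q)\to\lim_kT(Y_q\otimes A/I^k)$ are fully faithful. Our point is in the image for $q=0$, by lifting to the atlas, and hence for all $q$. So it comes from some $s\in T(Y_\bullet)$.

For coherent $F$ on $T$, the sheaf $s^*F$ is a coherent sheaf on the formal completion of $X$. By Grothendieck's existence theorem it comes from $X$. Thus $s$ descends linearly, and by Lemma \ref{field} it descends over a finite extension of each residue field. Apply (d) \'etale locally on $X$.
\eop

Statement (a) extends at once to locally geometric $T$. The next consequence will be used in \S6; similar pushouts for $1$-stacks occur in \cite{BHL}.

\begin{corollary}\label{blowup}
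Let $g:X'\to X$ be a proper morphism of separated algebraic spaces of finite type over $\zz$, which is an isomorphism outside $V(\Ii)$. Put $\Jj=\Ii\Oo_{X'}$, $Z_j=V(\Ii^j)$ and $E_j=V(\Jj^j)$. Suppose that $\Ii^j/\Ii^{j+1}\cong Rg_*(\Jj^j/\Jj^{j+1})$ by the natural map for all $j\geq k$. Then for admissible geometric $T\to X$,
$$T(X)=T(X')\times_{T(E_k)}T(Z_k).$$
\end{corollary}
\pf We may assume $X=\Spec A$. Let $f\in\Ii$. Apply (c) to $A$, and to the affine schemes \'etale over $X'$. Since $g$ is an isomorphism where $f$ is invertible, we get
$$T(A)=T(X')\times_{T(X'\otimes\widehat A)}T(\widehat A).$$
Repeating this for a set of generators gives the same formula for the $\Ii$-adic completion. By (a), $T(A)$ is then the limit of the spaces $T(X')\times_{T(E_j)}T(Z_j)$. For $j\geq k$, the hypothesis and (3) give $T(Z_{j+1})=T(Z_j)\times_{T(E_j)}T(E_{j+1})$. So the tower is constant from $j=k$ on.
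\eop

\numero{A test family}

Let $\Cc\to{\bf A}^1=\Spec\zz[u]$ be the family of cubics $y^2z+xyz=x^3+uz^3$, and put
$$\Xx=\pp^1\times\Cc\to{\bf A}^1.$$
Fix an algebraically closed field $K$ which is not algebraic over a finite field, and put $R=K[[u]]$. The scheme $\Xx_R$ is regular, and the special fiber $\Cc_0$ of $\Cc_R$ is a nodal rational curve. Call a stack $T$ over $K$ {\em algebraizing} if $T(\Xx_R)=\lim T(\Xx_{R/u^k})$. The first half of the following proof adapts an example of Raynaud (\cite{Ra}, XIII); compare \cite{HR}.

\begin{proposition}\label{necessary}
An algebraizing locally geometric stack $T$ is admissible at each $t\in T(K)$.
\end{proposition}
\pf Algebraizing stacks are closed under fiber products and under passing to locally closed substacks. They include the admissible ones, by Theorem \ref{alg}. So for $i\geq1$ the connected component $T_i$ of the base point in $\Omega_t^{i-1}T$ is algebraizing. Its fundamental group is $\pi_i(T,t)$.

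The covering of $\Cc_0$ by an infinite chain of lines has a class $\theta\in H^1(\Cc_0,\zz)$ of infinite order. It extends uniquely to the thickenings of $\Cc_0$, giving compatible maps $\Xx_{R/u^k}\to\pp^1\times B\zz$. Thus, for algebraizing $T'$, any map $\pp^1\times B\zz\to T'$ gives a map on the special fiber which extends to $\Xx_R$.

Suppose $G=\pi_i(T,t)$ is not affine. Let $T'$ be the fiber of $T_i\to B(G/G^0)$. It is algebraizing, with fundamental group $G^0$, and $G^0$ surjects onto a nonzero abelian variety $A$. Choose $g\in G^0(K)$ whose image $a\in A(K)$ has infinite order. The loop $g$ defines a map $B\zz\to T'$. The resulting $A$-torsor $\theta\cdot a$ on $\pp^1\times\Cc_0$ has infinite order, since every map from a chain of lines to $A$ is constant. But $H^1(\Xx_R,A)$ is torsion: as $\Xx_R$ is regular, Weil's extension theorem embeds it in the Galois cohomology of the function field. This is a contradiction, so all the $\pi_i(T,t)$ are affine.

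Now suppose $i\geq2$ is the largest index such that $H=\pi_i(T,t)$ contains $\Gm$. Then $\Gm$ is a direct factor of $H$. Let $T'$ be the fiber of $T_{i-1}\to B\pi_{i-1}(T,t)$. It is algebraizing and $1$-connected, with $\pi_2=H$ and higher homotopy groups almost unipotent. The line bundle $\Oo(1)$ gives a map
$$\pp^1\to B\Gm\to BH=\tau_{\leq1}\Omega T'.$$
This lifts to $\Omega T'$, because by (5) the cohomology of $\pp^1_K$ with almost unipotent coefficients vanishes in degrees $\geq3$. By adjunction we get $\pp^1\times B\zz\to T'$.

Projecting to $K(\Gm,2)$ gives the class $\pm[\Oo(1)]\cup\theta\in H^2(\pp^1\times\Cc_0,\Gm)$. For the projection $q$ to $\Cc_0$ we have $\tau^{\leq1}Rq_*\Gm=\Gm\oplus\zz[-1]$. So cup product with $[\Oo(1)]$ is injective on $H^1(\Cc_0,\zz)$, and our class has infinite order. But $H^2(\Xx_R,\Gm)$ is torsion since $\Xx_R$ is regular (\cite{Gr}, Proposition 1.4). This is again a contradiction.
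\eop

\numero{Maps into admissible $n$-stacks}

\begin{theorem}\label{main}
Let $X\to S$ be a proper, flat, finitely presented morphism of algebraic spaces, and $T\to X$ an admissible locally geometric $n$-stack. Then $\Gamma(X/S,T)$ is an admissible locally geometric $n$-stack over $S$.
\end{theorem}
\pf Here we show that $\Gamma(X/S,T)$ is an Artin $n$-stack, and that it is admissible provided it is locally geometric. The proof is completed in \S6.

We may assume that $S$ is affine. Open substacks of $T$ give open substacks of $\Gamma(X/S,T)$, by properness, so we may assume that $T$ is geometric. Spread everything out over a ring of finite type over $\zz$. The image in the base of the non-admissible locus is constructible by Lemma \ref{constr}. It misses the image of $S$, so it disappears on enlarging the ring. Thus we may assume that $S$ is of finite type over $\zz$.

Regard $T$ as a derived stack, and for a simplicial ring $A$ over $S$ put $F(A)=T(X\times_S\Spec A)$, using the derived fiber product. By flatness this extends $\Gamma(X/S,T)$. Lurie's theorem (\cite{Lu}, Theorem 7.5.1; see also \cite{Pr}, \S1) says that $F$ is a derived Artin $n$-stack, almost of finite presentation, if the following hold.

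\smallskip\noindent
(i) $F$ is an \'etale hypersheaf, cohesive and nilcomplete. It is $n$-truncated on discrete rings, and commutes with filtered colimits of $k$-truncated rings for each $k$.

\noindent
(ii) Its tangent modules at points over domains of finite type are finitely generated.

\noindent
(iii) $F(R)=\lim F(R/\mm^i)$ for every complete noetherian local ring $(R,\mm)$ over $S$.

\smallskip\noindent
The properties (i) are inherited from $T$, by using the nerve of an affine \'etale cover of $X$. The modules in (ii) are ${\rm Ext}^j(s^*L_{T/X},\Oo_{X_A})$, which are finite by properness. Together (i) and (ii) imply that $F$ has an almost perfect cotangent complex (\cite{Lu}, Theorem 7.4.1).

For good $R$, (iii) is Theorem \ref{alg}(a). We reduce to this case by a version of Schlessinger's construction of hulls \cite{Sc}. Let $(\xi_i)\in\lim F(R/\mm^i)$. The point $\xi_1$ comes from $\eta_1\in F(k_0)$ for a finitely generated subfield $k_0\subset R/\mm$. Starting with $P_1=k_0$, define artinian local rings $(P_i,\mm_i)$ with residue field $k_0$, and points $\eta_i\in F(P_i)$, as follows. Put
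$$M_i=L_{P_i/F}\otimes^Lk_0,\qquad N_i=H_1(M_i).$$
The space $N_i$ is finite dimensional. A projection $M_i\to N_i[1]$ defines a square-zero extension $P_{i+1}$ of $P_i$ by $N_i$, together with an extension $\eta_{i+1}$ of $\eta_i$. In the transitivity sequence
$$H_1(M_{i+1})\to H_1(M_i)\to N_i\to H_0(M_{i+1})\to H_0(M_i)$$
the second arrow is an isomorphism. So the first is zero and the last is injective. Hence $H_0(M_i)\to H_0(M_1)$ is injective, and so $N_1\to H_1(L_{k_0/P_i})=\mm_i/\mm_i^2$ is surjective. The $P_i$ thus have bounded embedding dimension. Their limit $P$ is a complete noetherian local ring, and the limit topology is its adic topology. Since $k_0$ is finitely generated, $P$ is good, so $(\eta_i)$ comes from some $\eta\in F(P)$.

Suppose we have a map $P_i\to R/\mm^i$ carrying $\eta_i$ to $\xi_i$. The obstruction to lifting it to $R/\mm^{i+1}$ over $F$ lies in $Hom(N_i,\mm^i/\mm^{i+1})$. It dies on $P_{i+1}$, because $N_{i+1}\to N_i$ is zero. In the limit we get $P\to R$ carrying $\eta$ to a point which induces $(\xi_i)$. So the map in (iii) is surjective on $\pi_0$. The same argument applies to its iterated path spaces, on replacing $T$ by $\Isom$ stacks. This proves (iii).

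Finally let $K$ be an algebraically closed field over $S$, enlarged as in \S4. Theorem \ref{alg}(a), applied to $X_K\times_K\Xx_{K[[u]]}$, shows that $\Gamma(X/S,T)_K$ is algebraizing. If it is locally geometric, it is admissible by Proposition \ref{necessary}.
\eop

\begin{theorem}\label{iff}
For a locally geometric $n$-stack $T$ over a scheme $S$, the following are equivalent.

{\rm(a)} $T$ is admissible.

{\rm(b)} $Hom(X/S',T)$ is locally geometric for every $S'\to S$ and every proper, flat, finitely presented $X\to S'$.

{\rm(c)} $Hom(\Xx_S/{\bf A}^1_S,T)$ is an Artin stack.
\end{theorem}
\pf Theorem \ref{main} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is trivial. For algebraically closed $K$, any Artin stack $F$ satisfies $F(K[[u]])=\lim F(K[u]/u^k)$: lift to a smooth chart and use induction on the $\Isom$ stacks. So (c) implies that the geometric fibers of $T$ are algebraizing, and (a) follows from Proposition \ref{necessary}.
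\eop

{\em Remark:} The stack $K(\Gm,2)$ is geometric and not admissible. It therefore contradicts Conjectures 2, 3 and 4 of \cite{Si}.

\numero{Finite type}

It remains to prove that the diagonals of $\Gamma(X/S,T)$ are quasi-compact. In this section $S$ is of finite type over $\zz$. Call a proper flat morphism $X\to S$ {\em bounded} if $\Gamma(X_{S'}/S',T)$ is locally geometric for every $S'$ of finite type over $S$ and every admissible locally geometric $T\to X_{S'}$. Since the iterated diagonals are computed by $\Isom$ stacks, this is the same as asking that
$$\Gamma(X_{S'}/S',\Isom(s_1,s_2))$$
always be quasi-compact. We must show that every $X\to S$ is bounded.

\begin{lemma}\label{bounded}
Boundedness can be checked over the pieces of a finite locally closed partition of $S$. Finite flat morphisms are bounded. A composition of bounded morphisms is bounded.
\end{lemma}
\pf A finite union of quasi-compact sets is quasi-compact, which gives the first statement. Suppose $X\to S$ is finite flat, with $S$ affine, and let $V$ be an atlas of a geometric stack $J\to X$. Then the affine scheme $\Gamma(X/S,V)$ surjects onto $\Gamma(X/S,J)$, since the geometric fibers of $X$ are unions of strictly henselian schemes. This gives the second. For $X\to Y\to S$ we have $\Gamma(X/S,T)=\Gamma(Y/S,\Gamma(X/Y,T))$. The inner stack is locally geometric, and so admissible by \S5.
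\eop

\begin{proposition}\label{line}
The morphism $\pp^1_S\to S$ is bounded.
\end{proposition}
\pf We use ultraproducts, as van den Dries and Schmidt \cite{DS} do to obtain bounds in polynomial rings. Let $S$ be affine, let $I=\Isom(s_1,s_2)\to\pp^1_S$, and suppose that $M=\Gamma(\pp^1_S/S,I)$ is not quasi-compact.

Consider the directed set of pairs $\lambda=(W,r)$, where $W\subset M$ is a quasi-compact open substack and $r\in{\bf N}$. For each $\lambda$ choose a geometric point $x_\lambda\in M(K_\lambda)$ outside $W$. Choose an ultrafilter containing all the sets $\{\lambda\geq\lambda_0\}$. It is countably incomplete because of the index $r$. Write $\up$ for ultraproducts, and put $K=\up K_\lambda$, an algebraically closed field. Finitely presented objects over $K$ spread out, so they have components over $K_\lambda$ for almost all $\lambda$. We will show that
\begin{equation}\label{ultra}
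I(\pp^1_K)=\up I(\pp^1_{K_\lambda}).
\end{equation}
Then $(x_\lambda)$ is a $K$-point of $M$ and lies in a quasi-compact open substack. Almost all the $x_\lambda$ lie in that same substack, which is a contradiction.

Let $C$ be a smooth projective curve over $K$, $U\subset C$ a dense open set, and $t$ a local equation of $C-U$. Let $O_\lambda$ be the product of the completed local rings of $C_\lambda$ at the points of $C_\lambda-U_\lambda$. Put $L_\lambda=O_\lambda[1/t]$ and $O^*=\up O_\lambda$. For an admissible geometric stack $J\to U$ define
$$J^\natural(U)=\up J_\lambda(U_\lambda)\times_{\up J_\lambda(L_\lambda)}J(O^*[1/t]).$$
The last factor imposes a uniform bound on poles. Say that $J$ has property $(\natural)$ if $J(U)\to J^\natural(U)$ is an equivalence. For $U=C=\pp^1$ and $J=I$ this is (\ref{ultra}).

\smallskip
{\em Step 1: if $J$ has $(\natural)$ over $U'=U-\{z\}$, it has $(\natural)$ over $U$.} Let $t$ be a parameter at $z$ and $O_z^*=\up K_\lambda[[t]]$. We have $\up J_\lambda(K_\lambda[[t]])=J(O_z^*)$. This is clear for affine $J$. It follows in general by induction on the level, since points over $K_\lambda[[t]]$ lift to an atlas.

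The element $t$ acts invertibly on the ideal $\bigcap t^kO_z^*$. The quotient by this ideal is $K[[t]]$, by countable incompleteness. So Theorem \ref{alg}(b) gives
$$J(O^*_z)=J(O^*_z[1/t])\times_{J(K((t)))}J(K[[t]]).$$
Combining this with Theorem \ref{alg}(c) at $z$ on each $C_\lambda$, we find
$$J^\natural(U)=J^\natural(U')\times_{J(K((t)))}J(K[[t]]).$$
The same formula holds without the $\natural$, by Theorem \ref{alg}(c) on $C$. This proves the step.

\smallskip
{\em Step 2: if $G$ is almost unipotent over the function field, then all the $K(G,j)$ have $(\natural)$ over a small enough affine $U$.} The claim is that the complex $R\Gamma(U,G)$ is isomorphic to its $\natural$ version. This can be checked on a finite \'etale Galois cover of $U$. So by (5) we need only treat three groups.

For $\Ga$, let $D=C-U$. The $\natural$ version is
$$\mathop{\rm colim}_N\up R\Gamma(C_\lambda,\Oo(ND_\lambda))=\mathop{\rm colim}_NR\Gamma(C,\Oo(ND))=R\Gamma(U,\Oo).$$
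This also proves $(\natural)$ for every $J$ which is affine over $U$.

For $\mu_p$, shrink $U$ so that it has an \'etale function $x$. Then $x$ is a $p$-basis of $\Oo(U)$, $\Oo(U_\lambda)$ and $L_\lambda$. It is also one of $O^*[1/t]$, because $t$ is a $p$-basis of both $O^*$ and the semilocal ring of $C$ along $D$. For each of these rings $A$, the complex in (6) is $A\,dx\to A\,dx$. So the claim follows from the case of $\Ga$.

For $\zz/\ell$, we have $R\Gamma(U,\zz/\ell)=\up R\Gamma(U_\lambda,\zz/\ell)$ by generic base change in \'etale cohomology. Each factor of $O^*[1/t]$ is a henselian valuation ring with residue field $K((t))$. Its cohomology, like that of $K_\lambda((t))$, has a basis consisting of $1$ and the Kummer class of $t$. Thus $R\Gamma(O^*[1/t],\zz/\ell)=\up R\Gamma(L_\lambda,\zz/\ell)$, and the claim follows.

\smallskip
{\em Step 3.} Over the function field of $\pp^1_K$, the stack $I$ is either empty or a form of a loop stack of $T$. So its truncations are geometric, its $\pi_0$ is affine, and all its other homotopy groups are almost unipotent. Spread out its Postnikov tower to a tower $I_n\to\cdots\to I_0$ of admissible geometric stacks over some $U$, with $I_0$ affine. Then $I_0$ has $(\natural)$.

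Suppose $I_{j-1}$ has $(\natural)$. The functor $J\mapsto J^\natural(U)$ preserves fiber products. So to get $(\natural)$ for $I_j$, it suffices to prove it for the fiber over each point of $I_{j-1}(U)$. Over a smaller open set $U'$ this fiber has the form $U'\times_{K(G,j+1)}U'$, with $G$ as in Step 2. It therefore has $(\natural)$ over $U'$, and over $U$ by Step 1. Thus $I$ has $(\natural)$ over $U$, and Step 1 gives (\ref{ultra}).
\eop

\noindent{\em End of the proof of Theorem \ref{main}:} We show that $X\to S$ is bounded by induction on the maximal dimension $d$ of the fibers. The case $d=0$ is in Lemma \ref{bounded}. By noetherian induction we may assume that $S$ is integral, and we may shrink it. We may also assume that the generic fiber $X_\eta$ has dimension $d\geq1$. Put $e=\max(d-1,1)$.

Choose an affine open $U\subset X_\eta$ which is dense in the union of the $d$-dimensional components, and a map $U\to\pp^e$ which is dominant on each component. By the results of Raynaud and Gruson for algebraic spaces (\cite{RG}, \S5.7), this map extends to a blow-up of $X_\eta$ with center outside $U$. By their flattening theorem, there is then a blow-up $Y_\eta\to\pp^e$ over which the strict transform $X'_\eta$ is flat. The composite $X'_\eta\to X_\eta$ is a blow-up whose center misses the generic points of $U$, and so has dimension $<d$. The fibers of $X'_\eta\to Y_\eta$ have dimension $\leq d-e$.

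Spread this out, with $X'\to X$ the blow-up of an ideal $\Ii$, and use the notation of Corollary \ref{blowup}. Its hypothesis holds for large $k$, by Serre's theorem on the cohomology of $Proj$. Shrink $S$ so that $X'$, $Y$ and the graded algebras of $\Ii$ and $\Jj$ are flat over $S$. The hypothesis is then preserved by base change, so
$$\Gamma(X/S,T)=\Gamma(X'/S,T)\times_{\Gamma(E_k/S,T)}\Gamma(Z_k/S,T),$$
and similarly over any $S'$ of finite type over $S$.

The spaces $Z_k$ and $E_k$ are bounded by induction. If $d=1$, then $X'$ is finite flat over $Y=\pp^1_S$. If $d\geq2$, both $X'\to Y$ and $Y\to S$ are bounded by induction. In either case $X'\to S$ is bounded, by Lemma \ref{bounded} and Proposition \ref{line}. Hence $X\to S$ is bounded.
\eop

\subnumero{Two consequences}

In the following statements $f:X\to S$ is as in Theorem \ref{main}. The first extends the relative assertion in Simpson's theorem.

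\begin{corollary}\label{relative}
Let $T\to S$ be admissible and geometric, with geometric truncations and flat $\pi_i$ for $i\geq2$ (for example, connected over a field). Then $Hom(X/S,T)\to Hom(X/S,\tau_{\leq1}T)$ is a geometric morphism.
\end{corollary}
\pf For $i\geq2$, the map $\tau_{\leq i}T\to\tau_{\leq i-1}T$ is a base change of the zero section of $K(\pi_i/\tau_{\leq1}T,i+1)\to\tau_{\leq1}T$. Applying $Hom(X/S,-)$ to this section gives a section of a morphism between locally geometric stacks. Such a section is a base change of the diagonal, hence geometric.
\eop

\begin{corollary}\label{flat}
Let $G$ be a commutative finite locally free group scheme over $X$. Then $\Gamma(X/S,K(G,n))$ is geometric over $S$ for every $n$. If $S$ is reduced and noetherian, then $R^nf_*G$ is a flat affine group scheme of finite type over a dense open subset of $S$.
\end{corollary}
\pf The stack is the loop stack of the locally geometric stack $\Gamma(X/S,K(G,n+1))$. The sheaf $R^nf_*G$ is $\pi_1$ of the latter along its zero section. By (4) it is a flat group space of finite type over a dense open subset. Its generic fibers are affine by admissibility.
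\eop

\numero{De Rham theory}

In this section $S$ has characteristic zero. Recall that a smooth formal groupoid on $X$ over $S$ has as its object of morphisms a formal scheme $\Lambda$, supported along the identity and formally smooth over $X$. Its conormal sheaf $\Omega_\Lambda$ along the identity is a vector bundle. The quotient stack is written $X_\Lambda$. If $X$ is smooth and $\Lambda$ is the completed diagonal of $X\times_SX$, this is $X_{DR/S}$.

\begin{theorem}\label{derham}
Let $X\to S$ be proper, flat and finitely presented, with a smooth formal groupoid $\Lambda$. Let $T\to S$ be admissible and locally geometric. Then $Hom(X_\Lambda/S,T)$ is locally geometric. If $X\to S$ is smooth and projective and $T$ is geometric, then $Hom(X_{DR/S}/S,T)$ is geometric.
\end{theorem}
\pf Let $\Lambda_\bullet$ be the nerve of the groupoid, $J_\bullet$ the ideal of $X$ in it, and $\Lambda^{(k)}_\bullet=V(J_\bullet^{k+1})$. Each $\Lambda^{(k)}_q$ is finite locally free over $X$. We have
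$$Hom(X_\Lambda/S,T)=\lim_kF_k,\qquad F_k=\Tot Hom(\Lambda^{(k)}_\bullet/S,T).$$
A totalization of $n$-stacks is a finite limit, so $F_k$ is locally geometric by Theorem \ref{main}.

By (3), the fibers of $F_k\to F_{k-1}$ are spaces of null-homotopies in
$$Map\big(s^*L_T,\Tot(J_\bullet^k/J_\bullet^{k+1})[1]\big),$$
where $s$ is the underlying map on $X$. The cosimplicial module $J_\bullet/J_\bullet^2$ has normalized complex $\Omega_\Lambda[-1]$, and $J_\bullet^k/J_\bullet^{k+1}$ is its $k$-th symmetric power. In characteristic zero the totalization of this power is $(\bigwedge^k\Omega_\Lambda)[-k]$, which vanishes when $k$ exceeds the rank of $\Omega_\Lambda$. So the tower $F_k$ is eventually constant. This proves the first statement. The proof of Corollary \ref{relative} now applies to $X_\Lambda$ as well.

For the second statement only quasi-compactness remains. We may assume that $S$ is affine of finite type over ${\bf Q}$ and, after an \'etale base change, that the fibers of $X$ are geometrically connected. Consider a map $(X_K)_{DR}\to T$ over an algebraically closed field $K$. The inverse image in $X_K$ of a closed substack has an ideal stable under vector fields, so it is either empty or all of $X_K$. Thus the map factors through one stratum $Z$. The induced map to the affine scheme $\pi_0(Z)$ is constant. We may therefore replace $T\to S$ by $Z\to\pi_0(Z)$.

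Quasi-compactness can be checked after a surjective base change of finite type. So we may assume that $Z$ has a section, and $\tau_{\leq1}Z=BG$. By Corollary \ref{relative} for $X_{DR/S}$, it suffices to treat $BG$. By Chevalley's theorem, after stratifying again, $G$ is a closed subgroup of $H=GL_N\times\Gm$ with $H/G$ locally closed in a representation $W$ of $H$.

Consider the morphism
$$Hom(X_{DR/S}/S,BG)\to Hom(X_{DR/S}/S,BH).$$
Its fiber over a flat $H$-bundle consists of those horizontal sections of the associated bundle with fiber $W$ which lie in $H/G$. This is a locally closed subscheme of an affine scheme of finite type, so the morphism is quasi-compact. The target is quasi-compact because vector bundles of given rank with integrable connection form a bounded family \cite{Si3}.
\eop

\end{document}
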